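\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{url}

\title{Discontinuous homomorphisms and the size of the continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\st}{st}
\newcommand{\down}{{\downarrow}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\begin{abstract}
We show that $C(X)$ can have a discontinuous homomorphism into a Banach algebra, for every infinite compact Hausdorff space $X$, while the continuum takes any prescribed value of uncountable cofinality. This settles the problem, going back to Woodin, of how large the continuum can be in the presence of such homomorphisms. The earlier constructions require $2^{\aleph_0}<\aleph_\omega$.
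\end{abstract}

\maketitle

\section{Introduction}

This paper is about \emph{ultrapowers of the reals} and their role in the theory of \emph{automatic continuity}. For a compact Hausdorff space $X$, let $C(X)$ be the Banach algebra of continuous complex-valued functions on $X$. Kaplansky's problem (see \cite{Kaplansky1949}) asks whether every algebra homomorphism from $C(X)$ into a Banach algebra is continuous. Under CH, Dales \cite{Dales1979} and Esterle \cite{Esterle1978a,Esterle1978b} independently found counterexamples for every infinite $X$. Solovay and Woodin showed that consistently there are none (see \cite{DalesWoodin1987}).

The use of CH in Esterle's construction can be reduced to one order-theoretic property of the ordered field $\mathbb{R}^\omega/U$, where $U$ is an ultrafilter on $\omega$. We identify $\mathbb{R}$ with the subfield of constant sequences.

\begin{definition}
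A linear order is $\alpha_1$ if it has no strictly increasing and no strictly decreasing sequence of length $\omega_1$. We say that $\mathbb{R}^\omega/U$ is a \emph{$\beta_1$-field} if it is the union of an increasing $\omega_1$-sequence of real closed $\alpha_1$ subfields containing $\mathbb{R}$.
\end{definition}

The usual definition only asks for a chain of $\alpha_1$ subfields. We will verify the version above, which is formally stronger. The following is a theorem of ZFC.

\begin{thm}[Esterle \cite{Esterle1978a,Esterle1978b}; see also \cite{Woodin1993,DalesWoodin1996}]\label{thm:esterle}
Suppose that $\mathbb{R}^\omega/U$ is a $\beta_1$-field for some non-principal ultrafilter $U$ on $\omega$. Then for every infinite compact Hausdorff space $X$ there is a discontinuous homomorphism from $C(X)$ into a Banach algebra.
\end{thm}

Woodin \cite{Woodin1993} proved that the hypothesis holds after adding $\aleph_2$ Cohen reals to a model of CH. So discontinuous homomorphisms do not imply CH, and this left open whether they put any bound on the continuum. Dumas \cite{Dumas2024} reached $2^{\aleph_0}=\aleph_3$ using a simplified $(\omega_1,2)$-morass, and also states a version for $\aleph_n$, $n\in\omega$, based on morasses of higher finite gap. In a different direction, Aoki \cite{Aoki2024} combined a $\beta_1$ ultrapower with the failure of CH and a weak forcing axiom. As far as we know, no model with a discontinuous homomorphism and $2^{\aleph_0}>\aleph_\omega$ has been constructed before. We will show that there is no bound at all. In place of morasses we start from the following, much simpler, objects.

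\begin{definition}
A \emph{cofinal Kurepa family} on $\kappa$ is a family $\mathcal{K}$ of countable subsets of $\kappa$ such that every countable subset of $\kappa$ is contained in a member of $\mathcal{K}$, and $\{Y\cap Y' : Y'\in\mathcal{K}\}$ is countable for each $Y\in\mathcal{K}$.
\end{definition}

\begin{thm}[Juh\'asz, Nagy and Weiss \cite{JNW1979}; see also \cite{Todorcevic2007}]\label{thm:jnw}
There is a cofinal Kurepa family on $\aleph_n$ for every $n\in\omega$. If $V=L$, there is one on every cardinal of uncountable cofinality.
\end{thm}

In \cite{JNW1979} this is phrased topologically. It is shown there that these cardinals carry regular, countably compact, locally countable topologies in which countable sets have countable closure. The compact open sets of such a space form a cofinal Kurepa family. Our main result is the following.

\begin{thm}\label{thm:main}
Assume CH. Let $\kappa$ be an infinite cardinal with $\kappa^{\aleph_0}=\kappa$ that carries a cofinal Kurepa family. Then there is a cofinality-preserving forcing extension in which
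\begin{enumerate}
\item $2^{\aleph_0}=\kappa$,
\item $\mathbb{R}^\omega/U$ is a $\beta_1$-field for some non-principal ultrafilter $U$ on $\omega$,
\item for every infinite compact Hausdorff space $X$, there is a discontinuous homomorphism from $C(X)$ into a Banach algebra.
\end{enumerate}
In particular, over $L$ this can be done for every $\kappa$ of uncountable cofinality.
\end{thm}

The guiding idea comes from Schilhan's work on splitting trees \cite{Schilhan2021,Schilhan2020}. He passes to trees whose branches are \emph{mutually Cohen generic} over a countable model. A statement about finitely many branches is then decided by a finite condition, and it survives when the branches are exchanged for others satisfying the same condition. In \cite{Schilhan2021} this is used to refute the weak Sacks property and to canonize equivalence relations, and it is noted that the same technique assembles a P-point from $\aleph_1$ many Borel sets.

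We will similarly cover $\mathbb{R}^\omega$ by $\aleph_1$ many pieces. Each piece consists of the values of countably many names at tuples of Cohen reals that are mutually generic over their common part. We then build $U$ so that comparisons within a piece are decided by finite conditions, in a way that depends only on the shape of the tuples. An $\omega_1$-chain in a piece would contain two terms that can be exchanged, which is absurd.

The exchange is a form of Kunen's isomorphism of names argument \cite{Kunen1968}. The ultrafilter is in the spirit of the invariant prime ideals of Halpern and L\'evy \cite{HalpernLevy1971} and of Pincus \cite{Pincus1977}. Our tuples are infinite and may overlap, however, and we obtain $U$ from a recursion of ultrafilter limits rather than from a partition theorem. Apart from standard facts, the only results that we quote are Theorems~\ref{thm:esterle} and~\ref{thm:jnw}.

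In Section 2 we force a partial order that will index the Cohen reals and control the overlaps. The ultrafilter is constructed in Section 3. In Section 4 we analyze its ultrapower and prove Theorem~\ref{thm:main}.

\section{Support lattices}

For an element $x$ of a partial order we write $\down x=\{y : y\leq x\}$.

\begin{definition}
A \emph{support lattice} is a non-empty well-founded partial order $I$ such that any two elements have a greatest lower bound, every $\down x$ is countable, and every countable subset of $I$ has an upper bound.
\end{definition}

\begin{thm}\label{thm:lattice}
Under the assumptions of Theorem~\ref{thm:main}, there is a $\sigma$-closed $\aleph_2$-cc forcing that adds a support lattice of size $\kappa$.
\end{thm}

The forcing resembles the ones that add simplified morasses and semimorasses (see \cite{Velleman1984,Koszmider1995}). The difference is that our conditions have to anticipate the roots over which they will be amalgamated.

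Fix a cofinal Kurepa family $\mathcal{K}$ on $\kappa$. For each $a\in\kappa^\omega$ choose $K(a)\in\mathcal{K}$ containing $\ran a$. Also choose a sequence $t(a)\in\kappa^\omega$ that is eventually equal to $a$ and depends only on the class of $a$ modulo eventual equality. Call $W\subseteq\kappa$ \emph{closed} if
$$K(a)\cup\ran t(a)\subseteq W \quad\text{for all } a\in W^\omega.$$
Clearly $\kappa$ is closed, and intersections of closed sets are closed.

\begin{lemma}\label{lem:closed}
For every countable $X\subseteq\kappa$, the family $\{X\cap W : W \text{ closed}\}$ is countable and well-founded under inclusion.
\end{lemma}

\begin{proof}
Let $X\subseteq Y\in\mathcal{K}$ and let $W$ be closed. If $Y\cap W$ is non-empty, write it as $\ran a$. Then $Y\cap W\subseteq K(a)\subseteq W$, so $Y\cap W=Y\cap K(a)$. Hence there are only countably many sets $Y\cap W$, and so only countably many sets $X\cap W$.

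Suppose that $\langle X\cap W_n : n\in\omega\rangle$ is strictly decreasing. Replacing $W_n$ by $W_0\cap\dots\cap W_n$, we may assume that the $W_n$ decrease as well. Pick $\alpha_n\in W_n\setminus W_{n+1}$ and let $a=\langle\alpha_n : n\in\omega\rangle$. For each $n$, the sequence $a$ is eventually equal to a member of $W_n^\omega$, so $\ran t(a)\subseteq W_n$. But $t(a)(k)=\alpha_k\notin W_{k+1}$ for large $k$.
\end{proof}

The use of representatives in this proof is familiar from the construction of $\omega$-J\'onsson functions.

Call a countable family $p$ of countable subsets of $\kappa$ \emph{stable} if it is well-founded under inclusion and $Y\cap Z\in p$ whenever $Y\in p$ and $Z$ is either closed or a member of $p$.

\begin{lemma}\label{lem:top}
Let $p$ be stable and let $X\supseteq\bigcup p$ be a countable subset of $\kappa$. Then $p^X=p\cup\{X\cap W : W\text{ closed}\}$ is stable and has largest element $X$. Moreover, a member of $p^X$ that is contained in a member of $p$ belongs to $p$.
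\end{lemma}

\begin{proof}
By Lemma~\ref{lem:closed}, $p^X$ is the union of two countable well-founded families, so it is countable and well-founded. For $Y\in p$ and $W$ closed we have $Y\cap(X\cap W)=Y\cap W\in p$. This gives both the closure under intersections and the last statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Let $\mathbb{P}$ consist of the stable families $p$ that have a largest element $X_p$. Put $q\leq p$ if $p=\{Y\in q : Y\subseteq X_p\}$.

If $\langle p_n : n\in\omega\rangle$ is decreasing, then $p=\bigcup_n p_n$ is stable, because a decreasing sequence of sets that starts in $p_n$ stays in $p_n$. By Lemma~\ref{lem:top}, $p^X$ is a lower bound of the $p_n$, where $X=\bigcup p$. So $\mathbb{P}$ is $\sigma$-closed.

Next let $\mathcal{A}\subseteq\mathbb{P}$ be a maximal antichain. Using CH, take $N\preccurlyeq H(\theta)$ of size $\aleph_1$, for large regular $\theta$, such that $N^\omega\subseteq N$ and $N$ contains $\kappa$, $\mathbb{P}$, $\mathcal{A}$ and the maps $K$ and $t$. Then $W=N\cap\kappa$ is closed. Given $p\in\mathbb{P}$, the family
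$$p_0=\{Y\in p : Y\subseteq W\}$$
is a condition with largest element $X_p\cap W$, and $p_0\in N$. Choose $q\leq p_0$ in $N$ that extends a member of $\mathcal{A}\cap N$. Then $X_q\subseteq W$, and we note two things.
\begin{itemize}
\item A member of $q$ contained in $X_p$ is contained in $X_p\cap W$, so it belongs to $p_0\subseteq p$.
\item A member of $p$ contained in $X_q$ belongs to $p_0\subseteq q$.
\end{itemize}
For $Y\in p$ and $Z\in q$ we have $Y\cap Z=(Y\cap W)\cap Z\in q$. So $p\cup q$ is stable, and by Lemma~\ref{lem:top} and the two observations, $(p\cup q)^{X_p\cup X_q}$ extends both $p$ and $q$. Thus $\mathcal{A}\cap N$ is predense, and $\vert\mathcal{A}\vert\leq\aleph_1$.

Finally let $G$ be generic and order $I=\bigcup G$ by inclusion. If $Y\in p\in G$, then every member of $I$ below $Y$ is in $p$. Hence $I$ is well-founded, closed under intersections, and each $\down Y$ is countable. By Lemma~\ref{lem:top} and $\sigma$-closure, every countable subset of $\kappa$ is contained in a member of $I$. So countable subsets of $I$ are bounded, and $\kappa\leq\vert I\vert\leq\kappa^{\aleph_0}=\kappa$.
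\end{proof}

\section{Invariant ultrafilters}

From now on $I$ is a support lattice in the ground model $V$. Let $\rk(x)<\omega_1$ be the rank of $x$ in the well-founded order $I$. For each $x\in I$ fix a surjection $e_x\colon\omega\to\down x$ with $e_x(0)=x$.

\begin{definition}
A \emph{domain} is a finite, possibly empty, union of sets of the form $\down x$. An \emph{embedding} of a domain $D$ is an injection $\varphi\colon D\to I$ such that $\varphi\circ e_x=e_{\varphi(x)}$ for all $x\in D$. We then call $\varphi$ an \emph{isomorphism} from $D$ to $\varphi''D$.
\end{definition}

Domains are countable and closed under finite unions and intersections. A domain has only countably many subdomains, and every countable subset of $I$ is contained in a domain. An embedding maps $\down x$ onto $\down\varphi(x)$. So its range is a domain, and it preserves the order, in both directions, and the rank. An embedding of $D$ is determined by its values on the finitely many maximal elements of $D$. In particular, forcing adds no new embeddings.

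For a set $J$, let $\mathbb{C}_J$ be the forcing of finite partial functions from $J\times\omega$ to $2$. We view its generic as a family $c=\langle c_j : j\in J\rangle$ of elements of $2^\omega$. If $c$ is $\mathbb{C}_I$-generic and $\varphi$ is an embedding of $D$, then $c\circ\varphi$ is $\mathbb{C}_D$-generic. Our goal in this section is the following.

\begin{thm}\label{thm:invariant}
There are a $\mathbb{C}_I$-name $\dot U$ and, for each domain $D$, a $\mathbb{C}_D$-name $\dot U_D$ with the following property. For every $\mathbb{C}_I$-generic $c$, the set $U=\dot U[c]$ is a non-principal ultrafilter on $\omega$ in $V[c]$, and
$$U\cap V[c\circ\varphi]=\dot U_D[c\circ\varphi]$$
for every domain $D$ and every embedding $\varphi$ of $D$.
\end{thm}

To decide whether a set named over $D$ belongs to $U$, we will replace the top part of $D$ by auxiliary coordinates that approximate it, and take a limit of the answers for the resulting smaller domains. The limit is taken along an ultrafilter of the same kind, which may use the replaced point as a parameter. The next lemma shows that this terminates.

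For domains $P\subseteq D$, let $w(D/P)<\omega_1$ be the natural (Hessenberg) sum of the ordinals $\omega^{\rk(z)}$, where $z$ ranges over the maximal elements of $D$ that are not in $P$.

\begin{lemma}\label{lem:weight}
Let $P\subseteq D$ be domains.
\begin{enumerate}
\item If $D'$ is a domain and $P\subseteq D'\subsetneq D$, then $w(D'/P)<w(D/P)$.
\item If $x\notin P$ is maximal in $D$, then $w(D/(P\cup\down x))<w(D/P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $Z$ and $Z'$ be the sets of maximal elements outside $P$ of $D$ and $D'$ respectively. Then $Z\setminus D'\neq\emptyset$, and every element of $Z'\setminus Z$ lies strictly below an element of $Z\setminus D'$. So at least one term of the sum is removed, and each removed term is replaced by finitely many terms with smaller exponents. In (2), one term is removed and none is added.
\end{proof}

We now describe the auxiliary coordinates. No generic will be chosen for them. Let $\Lambda=2^{<\omega}\times\omega$, which we take to be disjoint from $I$, and call $\Lambda_\sigma=\{\sigma\}\times\omega$ the \emph{block} of $\sigma\in2^{<\omega}$. Let $\mathbb{B}_J$ be the Boolean completion of $\mathbb{C}_J$, computed in $V$. As usual $\mathbb{B}_J\subseteq\mathbb{B}_{J'}$ for $J\subseteq J'$. An injection $\rho\colon J\to J'$ induces a complete embedding of $\mathbb{B}_J$ into $\mathbb{B}_{J'}$, which we also denote by $\rho$. Embeddings of domains are extended by the identity on $\Lambda$.

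For a domain $D$, let $\mathbb{A}_D$ be the set of all sequences $A=\langle A_n : n\in\omega\rangle$ in $V$ such that, for some finite union $\Lambda'$ of blocks, all $A_n$ belong to $\mathbb{B}_{D\cup\Lambda'}$. This is a Boolean algebra under the coordinatewise operations. We say that $A$ is \emph{pure} if all $A_n$ belong to $\mathbb{B}_D$. A pure $A$ is a name for a subset of $\omega$. We write $A[d]$ for its value at a $\mathbb{C}_D$-generic $d$.

For a condition $q$, let $\bar q$ be the constant sequence with value $q$. Let $q_\sigma$ be the condition saying that the real with index $(\sigma,0)$ extends $\sigma$. Let $u_k$ be the sequence that is $0$ below $k$ and $1$ from $k$ on. For a $\mathbb{C}_D$-generic $d$, let $F_D(d)$ be the filter on $\mathbb{A}_D$ generated by
\begin{itemize}
\item the elements $u_k$, for $k\in\omega$,
\item the elements $\bar q_\sigma$, for $\sigma\in2^{<\omega}$,
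\item the elements $\bar q$, for the conditions $q\in\mathbb{C}_D$ that $d$ extends.
\end{itemize}
All these conditions are compatible, so $F_D(d)$ is proper.

\begin{lemma}\label{lem:star}
Let $\mathcal{U}\in V[d]$ be an ultrafilter on $\mathbb{A}_D$ containing $F_D(d)$. Then $\mathcal{U}^*=\{A[d] : A\in\mathcal{U}\text{ is pure}\}$ is a non-principal ultrafilter on $\omega$ in $V[d]$. For pure $A$, we have $A[d]\in\mathcal{U}^*$ if and only if $A\in\mathcal{U}$.
\end{lemma}

\begin{proof}
The map $A\mapsto A[d]$ is a homomorphism from the pure elements onto $\mathcal{P}(\omega)\cap V[d]$. If $A[d]\subseteq k$, then this is forced by some $q$ that $d$ extends. Then $A\wedge\bar q\wedge u_k=0$, and so $A\notin\mathcal{U}$. Both statements follow.
\end{proof}

For $x\in I$ and $m\in\omega$ put
$$H_{x,m}=\bigcup\{\down e_x(k) : k<m,\ e_x(k)\neq x\},\qquad T_{x,m}=\down x\setminus H_{x,m}.$$
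Then $x\in T_{x,m}$. The next observation is where we use greatest lower bounds.

\begin{lemma}\label{lem:tail}
If $D'$ is a domain and $x\notin D'$, then $D'\cap T_{x,m}=\emptyset$ for all large $m$. If $x$ is maximal in a domain $D$, then $D\setminus T_{x,m}$ is a domain for all large $m$.
\end{lemma}

\begin{proof}
The set $D'\cap\down x$ is a domain whose finitely many maximal elements are strictly below $x$. So it is contained in $H_{x,m}$ for large $m$. For the second statement, let $D'$ be generated by the maximal elements of $D$ other than $x$. Then $D\setminus T_{x,m}=D'\cup H_{x,m}$ for large $m$.
\end{proof}

For $x\in I$ and $\sigma\in2^m$, define $\rho_{x,\sigma}\colon I\cup\Lambda\to I\cup\Lambda$ by
$$\rho_{x,\sigma}(y)=\begin{cases}(\sigma,\min\{k : e_x(k)=y\}) &\text{if } y\in T_{x,m},\\ y&\text{otherwise.}\end{cases}$$
Note that $\rho_{x,\sigma}(x)=(\sigma,0)$. The map is injective outside $\Lambda_\sigma$. It therefore acts, term by term and as a Boolean embedding, on the elements of $\mathbb{A}_D$ that do not use the block $\Lambda_\sigma$. For any given $A\in\mathbb{A}_D$, the element $\rho_{x,\sigma}A$ is thus defined for all but finitely many $\sigma$.

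Finally we fix the ultrafilters at which the recursion starts. For a finite sequence $s$ of elements of $I$, let $P_s=\bigcup_{i<\vert s\vert}\down s(i)$. Call $s$ and $t$ \emph{conjugate} if there is an isomorphism $\varphi\colon P_t\to P_s$ with $\varphi\circ t=s$. There is at most one such $\varphi$. For one sequence $t$ in each conjugacy class, choose a $\mathbb{C}_{P_t}$-name for an ultrafilter on $\mathbb{A}_{P_t}$ containing $F_{P_t}$, and transport it to the other members of the class. We obtain, for every $s$ and every $\mathbb{C}_{P_s}$-generic $d$, an ultrafilter $\mathcal{W}_s(d)\supseteq F_{P_s}(d)$ in $V[d]$, such that
\begin{equation}\label{eq:base}
\mathcal{W}_s(d)=\varphi''\mathcal{W}_t(d\circ\varphi)
\end{equation}
whenever $\varphi\colon P_t\to P_s$ is an isomorphism with $\varphi\circ t=s$.

\begin{lemma}\label{lem:recursion}
For each finite sequence $s$ and each domain $D\supseteq P_s$ there is a $\mathbb{C}_D$-name, whose value at a generic $d$ we denote by $\mathcal{U}_{s,D}(d)$, such that the following hold for all generics $d$.
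\begin{enumerate}[label=(\alph*)]
\item $\mathcal{U}_{s,D}(d)$ is an ultrafilter on $\mathbb{A}_D$ containing $F_D(d)$.
\item If $D'$ is a domain and $P_s\subseteq D'\subseteq D$, then $\mathcal{U}_{s,D}(d)\cap\mathbb{A}_{D'}=\mathcal{U}_{s,D'}(d\restriction D')$.
\item If $\varphi\colon E\to D$ is an isomorphism, $P_t\subseteq E$ and $\varphi\circ t=s$, then $\mathcal{U}_{s,D}(d)=\varphi''\mathcal{U}_{t,E}(d\circ\varphi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We define the names and prove (a)--(c) by recursion on $w(D/P_s)$, for all pairs $(s,D)$ simultaneously. By Lemma~\ref{lem:weight}, the pairs occurring in (b) and (c) have weight at most $w(D/P_s)$. We describe the names by describing their values in $V[d]$, and we omit $d$ and its restrictions from the notation when there is no ambiguity.

If $D=P_s$, put $\mathcal{U}_{s,D}=\mathcal{W}_s$. Then (a) and (b) are trivial and (c) is \eqref{eq:base}.

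Suppose that $D\neq P_s$. The elements of $D\setminus P_s$ of largest rank are maximal in $D$, so there are finitely many of them. Let $x$ be the one for which $d_x$ is lexicographically largest. We call $x$ the \emph{pivot}. Write
$$D_m=D\setminus T_{x,m},\qquad\rho_m=\rho_{x,\,d_x\restriction m}.$$
By Lemma~\ref{lem:tail}, for large $m$ the set $D_m$ is a domain with $P_s\subseteq D_m\subsetneq D$. By Lemma~\ref{lem:weight}, the ultrafilters $\mathcal{U}_{s,D_m}$ for these $m$, and also $\mathcal{U}_{s^\frown x,D}$, have already been defined and satisfy (a)--(c). For $A\in\mathbb{A}_D$ let
$$S_A=\{m\in\omega : \rho_mA\in\mathcal{U}_{s,D_m}\},$$
where we leave out the finitely many $m$ for which this is not meaningful. The sequence of names for the $\mathcal{U}_{s,D_m}$ is in $V$, so $S_A\in V[d]$. We define
$$A\in\mathcal{U}_{s,D}\quad\text{if and only if}\quad S_A\in\mathcal{U}_{s^\frown x,D}^*.$$
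By Lemma~\ref{lem:star}, $\mathcal{U}_{s^\frown x,D}^*$ is a non-principal ultrafilter on $\omega$ in $V[d]$. So finite changes to $S_A$ are irrelevant.

(a): Modulo finite sets, $S_{A\wedge B}=S_A\cap S_B$ and $S_{\neg A}=\omega\setminus S_A$. Hence $\mathcal{U}_{s,D}$ is an ultrafilter. It remains to see that $S_A$ is cofinite for each generator $A$ of $F_D(d)$. The elements $u_k$ and $\bar q_\sigma$ are fixed by $\rho_m$ for large $m$ and belong to $F_{D_m}$.

Let $q\in\mathbb{C}_D$ be extended by $d$. Write $q=q'\cup q''$, where $q'$ is the part of $q$ at the index $x$. For large $m$, no index mentioned by $q''$ lies in $T_{x,m}$, so $\rho_m\bar q''=\bar q''\in F_{D_m}$. Also, for large $m$, the condition $\rho_mq'$ is weaker than $q_{d_x\restriction m}$, so $\rho_m\bar q'\in F_{D_m}$. Thus $\rho_m\bar q\in\mathcal{U}_{s,D_m}$ for large $m$.

(b): We may assume that $D'\neq D$. Let $A\in\mathbb{A}_{D'}$.

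If $x\notin D'$, then by Lemma~\ref{lem:tail} we have $D'\subseteq D_m$ and $\rho_mA=A$ for large $m$. By (b) for $(s,D_m)$, the set $S_A$ is cofinite when $A\in\mathcal{U}_{s,D'}$ and finite otherwise, as required.

If $x\in D'$, then $x$ is also the pivot for $(s,D')$. Put $D'_m=D'\setminus T_{x,m}$. For large $m$ we have $\rho_mA\in\mathbb{A}_{D'_m}$, and (b) for $(s,D_m)$ gives
$$\rho_mA\in\mathcal{U}_{s,D_m}\quad\text{if and only if}\quad\rho_mA\in\mathcal{U}_{s,D'_m}.$$
So $S_A$ agrees, modulo a finite set, with the corresponding set $S'_A\in V[d\restriction D']$ computed for $(s,D')$. By (b) for $(s^\frown x,D)$ and Lemma~\ref{lem:star}, the ultrafilters $\mathcal{U}^*_{s^\frown x,D}$ and $\mathcal{U}^*_{s^\frown x,D'}$ agree on $S'_A$. Hence $A\in\mathcal{U}_{s,D}$ if and only if $A\in\mathcal{U}_{s,D'}$.

(c): The pivot for $(t,E)$ at the generic $d\circ\varphi$ is $y=\varphi^{-1}(x)$, and $(d\circ\varphi)_y=d_x$. Moreover $\varphi''T_{y,m}=T_{x,m}$, and $\varphi\circ\rho_{y,\sigma}=\rho_{x,\sigma}\circ\varphi$ on $E\cup\Lambda$. Let $A\in\mathbb{A}_E$. By (c) for the pairs $(s,D_m)$, the set $S_A$ computed for $(t,E)$ at $d\circ\varphi$ agrees, modulo a finite set, with $S_{\varphi A}$ computed for $(s,D)$ at $d$. For pure $B\in\mathbb{A}_E$ we have $(\varphi B)[d]=B[d\circ\varphi]$. So (c) for $(s^\frown x,D)$ gives
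$$\mathcal{U}_{s^\frown x,D}(d)^*=\mathcal{U}_{t^\frown y,E}(d\circ\varphi)^*.$$
Therefore $A\in\mathcal{U}_{t,E}(d\circ\varphi)$ if and only if $\varphi A\in\mathcal{U}_{s,D}(d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:invariant}]
Let $\dot U_D$ name $\mathcal{U}_{\emptyset,D}^*$, and let $\dot U$ name the union of the sets $\dot U_D[c\restriction D]$ over all domains $D$. By (b) and Lemma~\ref{lem:star}, these ultrafilters cohere. By the ccc, every subset of $\omega$ in $V[c]$ lies in $V[c\restriction D]$ for some domain $D$. So $U$ is a non-principal ultrafilter with $U\cap V[c\restriction D]=\dot U_D[c\restriction D]$ for all $D$. If $\varphi\colon D\to E$ is an isomorphism, then $V[c\circ\varphi]=V[c\restriction E]$, and (c) gives $\dot U_D[c\circ\varphi]=\dot U_E[c\restriction E]$.
\end{proof}

\section{The Cohen model}

\begin{thm}\label{thm:beta}
Assume CH. Let $I$ be a support lattice, let $c$ be $\mathbb{C}_I$-generic and let $U$ be as in Theorem~\ref{thm:invariant}. Then, in $V[c]$, $\mathbb{R}^\omega/U$ is a $\beta_1$-field.
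\end{thm}

We begin with a $\Delta$-system lemma for domains, which is proved in $V$.

\begin{lemma}\label{lem:delta}
Let $\langle E_\xi : \xi<\omega_1\rangle$ be pairwise isomorphic domains. Then there are a domain $E$ and an uncountable $X\subseteq\omega_1$ such that $E_\xi\cap E_\eta=E$ for all distinct $\xi,\eta\in X$.
\end{lemma}

\begin{proof}
We claim that there is a domain $E$ such that, for every domain $Z\supseteq E$, there are uncountably many $\xi$ with $E_\xi\cap Z=E$. This suffices. We can then choose distinct $\xi_\nu$, for $\nu<\omega_1$, by applying the claim at step $\nu$ to a domain $Z$ that contains $E$ and all $E_{\xi_\mu}$ with $\mu<\nu$.

Suppose that the claim fails. For each domain $Y$ choose a domain $Z(Y)\supseteq Y$ such that $E_\xi\cap Z(Y)=Y$ for only countably many $\xi$. Let $\gamma<\omega_1$ be the common value of $w(E_\xi/\emptyset)$. Build an increasing sequence of domains $\langle Z_\beta : \beta\leq\gamma+1\rangle$ such that $Z(Y)\subseteq Z_{\beta+1}$ for every subdomain $Y$ of $Z_\beta$. Since $Z_{\gamma+1}$ has only countably many subdomains, there is $\xi$ with $E_\xi\cap Z(Y)\neq Y$ for all of them. Put $Y_\beta=E_\xi\cap Z_\beta$. Then
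$$Y_\beta\subsetneq E_\xi\cap Z(Y_\beta)\subseteq Y_{\beta+1}$$
for all $\beta\leq\gamma$. By Lemma~\ref{lem:weight}, the ordinals $w(Y_\beta/\emptyset)$, for $\beta\leq\gamma+1$, are strictly increasing and at most $\gamma$. This is impossible.
\end{proof}

Write $\mathbb{K}=\mathbb{R}^\omega/U$ and let $[f]\in\mathbb{K}$ be the class of $f$. An element $a\in\mathbb{K}$ is \emph{finite} if $\vert a\vert\leq n$ for some $n\in\omega$, and $\st(a)\in\mathbb{R}$ is then its standard part.

In $V$, fix a large regular $\theta$. By a \emph{model} we will mean a countable $M\preccurlyeq H(\theta)$ in $V$ that contains $I$ and the maps $x\mapsto e_x$ and $D\mapsto\dot U_D$. For a model $M$, a domain $D\in M$ and an embedding $\varphi$ of $D$, let
$$K_M(D,\varphi)=\bigl\{\,[\,\dot f[c\circ\varphi]\,] : \dot f\in M\text{ is a }\mathbb{C}_D\text{-name for an element of }\mathbb{R}^\omega\bigr\}.$$
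Let $K_M$ be the union of all these sets. We stress that $\varphi$ is not required to be in $M$. So $K_M$ will usually have size $\vert I\vert$, although it is described by countably many names.

\begin{lemma}\label{lem:field}
$K_M$ is a real closed subfield of $\mathbb{K}$, and $\st(a)\in K_M$ for every finite $a\in K_M$.
\end{lemma}

\begin{proof}
First consider a single $K_M(D,\varphi)$. The field operations, square roots of non-negative elements and roots of monic polynomials of odd degree can all be obtained coordinatewise. By elementarity, $M$ contains names for the results. The standard part of a finite $[f]$, for $f\in V[c\circ\varphi]$, is the limit of $f$ along $U\cap V[c\circ\varphi]=\dot U_D[c\circ\varphi]$. Since $\dot U_D\in M$, this too has a name in $M$. So $K_M(D,\varphi)$ has the stated properties, and it suffices to show that these fields form a directed family.

Given $(D_1,\varphi_1)$ and $(D_2,\varphi_2)$, let
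$$\Gamma=\{(u,v)\in D_1\times D_2 : \varphi_1(u)=\varphi_2(v)\}.$$
Finitely many pairs $(u,v)\in\Gamma$ correspond to the maximal elements of the domain $\varphi_1''D_1\cap\varphi_2''D_2$, and $\Gamma$ consists of the pairs $(e_u(k),e_v(k))$ for these $(u,v)$ and $k\in\omega$. As $D_1,D_2\subseteq M$, it follows that $\Gamma\in M$. By elementarity there are embeddings $\psi_1,\psi_2\in M$ of $D_1,D_2$ such that $\psi_1(u)=\psi_2(v)$ exactly when $(u,v)\in\Gamma$. Then $E=\psi_1''D_1\cup\psi_2''D_2$ is a domain in $M$, and
$$\chi=(\varphi_1\circ\psi_1^{-1})\cup(\varphi_2\circ\psi_2^{-1})$$
is an embedding of $E$. Since $c\circ\varphi_i=(c\circ\chi)\circ\psi_i$ and $\psi_i\in M$, both $K_M(D_i,\varphi_i)$ are contained in $K_M(E,\chi)$.
\end{proof}

The next lemma is the genericity argument announced in the introduction.

\begin{lemma}\label{lem:nochain}
$K_M$ is $\alpha_1$.
\end{lemma}

\begin{proof}
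As $K_M$ is a field, we only need to exclude increasing sequences. Suppose that some condition forces $\langle\dot a_\xi : \xi<\omega_1\rangle$ to be strictly increasing in $K_M$. Work in $V$. For each $\xi$ choose a stronger condition $q_\xi$, a pair $(D_\xi,\dot f_\xi)\in M$ and an embedding $\varphi_\xi$ of $D_\xi$ such that
$$q_\xi\Vdash\dot a_\xi=[\,\dot f_\xi[c\circ\varphi_\xi]\,].$$
Let $E_\xi$ be the range of $\varphi_\xi$. After passing to an uncountable set of indices we may assume the following.
\begin{enumerate}[label=(\roman*)]
\item $(D_\xi,\dot f_\xi)=(D,\dot f)$ does not depend on $\xi$.
\item The $E_\xi$ form a $\Delta$-system with root $E$, and $\varphi_\xi^{-1}\restriction E$ does not depend on $\xi$.
\item The $q_\xi$ are pairwise compatible and have the same size $n$.
\item There is $q\in\mathbb{C}_D$ such that $q_\xi\restriction(E_\xi\times\omega)=\varphi_\xi(q)$ for all $\xi$.
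\end{enumerate}
For (ii) we use Lemma~\ref{lem:delta} and the fact that $E$ has only countably many embeddings into $D$.

The sets $E_\eta\setminus E$ are pairwise disjoint, so each $q_\xi$ mentions indices from at most $n$ of them. Among any $N>2n+1$ of our ordinals, this rules out at most $nN<\binom{N}{2}$ pairs. So there are $\xi<\eta$ such that $q_\xi$ mentions no index in $E_\eta\setminus E$ and $q_\eta$ mentions no index in $E_\xi\setminus E$. Let $E^*=E_\xi\cup E_\eta$. Then
$$p:=(q_\xi\cup q_\eta)\restriction(E^*\times\omega)=\varphi_\xi(q)\cup\varphi_\eta(q).$$
By (ii), $\tau=(\varphi_\eta\circ\varphi_\xi^{-1})\cup(\varphi_\xi\circ\varphi_\eta^{-1})$ is an isomorphism of $E^*$ onto itself. It satisfies $\tau\circ\varphi_\xi=\varphi_\eta$, $\tau\circ\varphi_\eta=\varphi_\xi$ and $\tau(p)=p$.

Let $\dot S$ be a $\mathbb{C}_{E^*}$-name whose value at a generic $d$ is
$$\dot S[d]=\{k\in\omega : \dot f[d\circ\varphi_\xi](k)<\dot f[d\circ\varphi_\eta](k)\}.$$
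The condition $q_\xi\cup q_\eta$ forces $\dot a_\xi<\dot a_\eta$. So, by Theorem~\ref{thm:invariant}, it forces $\dot S[c\restriction E^*]\in\dot U_{E^*}[c\restriction E^*]$. This statement only involves $c\restriction E^*$, and hence
$$p\Vdash_{\mathbb{C}_{E^*}}\dot S\in\dot U_{E^*}.$$
Now let $c$ be any $\mathbb{C}_I$-generic extending $p$. Both $c\restriction E^*$ and $c\circ\tau$ are $\mathbb{C}_{E^*}$-generics extending $p$. By Theorem~\ref{thm:invariant} again, both $\dot S[c\restriction E^*]$ and $\dot S[c\circ\tau]$ belong to $\dot U[c]$. But these two sets are defined by opposite strict inequalities, so they are disjoint.
\end{proof}

It remains to add the constants. The following is a standard valuation-theoretic argument, which we include for completeness.

\begin{lemma}\label{lem:constants}
Let $K\subseteq\mathbb{K}$ be a real closed $\alpha_1$ subfield that contains the standard parts of its finite elements. Then the relative algebraic closure $L$ of $K(\mathbb{R})$ in $\mathbb{K}$ is real closed and $\alpha_1$.
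\end{lemma}

\begin{proof}
$L$ is real closed because $\mathbb{K}$ is. Say that non-zero $a,b$ have the same \emph{class} if $a/b$ and $b/a$ are finite, and order the classes by absolute value.

We first show that every non-zero element of $L$ has the class of an element of $K$. A non-zero element of the ring $K[\mathbb{R}]$ can be written as $\sum_ir_ia_i$, where the $a_i\in K$ are non-zero and the $r_i\in\mathbb{R}$ are linearly independent over $K\cap\mathbb{R}$. Choose $j$ with $\vert a_j\vert$ maximal. Then $\sum_ir_ia_i/a_j$ has standard part $\sum_ir_i\st(a_i/a_j)$. This is non-zero, because the $\st(a_i/a_j)$ lie in $K\cap\mathbb{R}$ and one of them is $1$. So $\sum_ir_ia_i$ has the class of $a_j$. Taking quotients gives the claim for $K(\mathbb{R})$. If $b\neq0$ is algebraic over $K(\mathbb{R})$, then two non-zero terms of a polynomial equation for $b$ have the same class. So a positive power of $b$ has the class of an element of $K$. As $K$ is real closed, so does $b$.

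It follows that the ordered set of classes of $L$ is $\alpha_1$. Suppose that $\langle a_\xi : \xi<\omega_1\rangle$ is strictly increasing in $L$. For fixed $\xi$, the class of $a_\eta-a_\xi$ is non-decreasing in $\eta>\xi$, so it has an eventual value $\lambda_\xi$. The $\lambda_\xi$ are non-increasing, so they have a constant value $\lambda$ from some $\xi_0$ on. Choose $b>0$ of class $\lambda$, and an increasing sequence $\langle\xi_\nu : \nu<\omega_1\rangle$ starting with $\xi_0$ such that each $a_{\xi_{\nu+1}}-a_{\xi_\nu}$ has class $\lambda$. Then $\st((a_{\xi_\nu}-a_{\xi_0})/b)$ is a strictly increasing $\omega_1$-sequence of reals, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:beta}]
A domain is a countable structure for the unary functions $x\mapsto e_x(k)$. So by CH in $V$, there are at most $\aleph_1$ many isomorphism classes of domains. For each domain $D$ there are also at most $\aleph_1$ many $\mathbb{C}_D$-names for elements of $\mathbb{R}^\omega$, up to forced equality. In $V$, choose an increasing sequence of models $\langle M_\alpha : \alpha<\omega_1\rangle$ whose union contains a representative $D$ of every isomorphism class, together with representatives of all these names for $D$.

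Every $f\in\mathbb{R}^\omega\cap V[c]$ lies in $V[c\restriction E]$ for some domain $E$. So $f=\dot f[c\circ\varphi]$, where $\varphi\colon D\to E$ is an isomorphism and $D,\dot f\in M_\alpha$ for some $\alpha$. Thus $\mathbb{K}=\bigcup_{\alpha<\omega_1}K_{M_\alpha}$. Let $L_\alpha$ be the relative algebraic closure of $K_{M_\alpha}(\mathbb{R})$ in $\mathbb{K}$. By Lemmas~\ref{lem:field}, \ref{lem:nochain} and~\ref{lem:constants}, the sequence $\langle L_\alpha : \alpha<\omega_1\rangle$ witnesses that $\mathbb{K}$ is a $\beta_1$-field.
\end{proof}

Putting everything together, we obtain the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First add a support lattice $I$ of size $\kappa$ by Theorem~\ref{thm:lattice}. This preserves cofinalities, CH and $\kappa^{\aleph_0}=\kappa$. Then force with $\mathbb{C}_I$. This is ccc and gives (1). Theorem~\ref{thm:beta} gives (2), and Theorem~\ref{thm:esterle} gives (3). In $L$, every $\kappa$ of uncountable cofinality satisfies $\kappa^{\aleph_0}=\kappa$, and it carries a cofinal Kurepa family by Theorem~\ref{thm:jnw}.
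\end{proof}

\begin{remark}
By K\"onig's theorem the continuum has uncountable cofinality, so the range of values obtained over $L$ is optimal. It includes $\aleph_{\omega+1}$, singular cardinals such as $\aleph_{\omega_1}$, and any inaccessible cardinal of $L$. For $\kappa=\aleph_n$ with $n\geq1$, Theorem~\ref{thm:main} applies to every model of CH.
\end{remark}

\begin{remark}
A $\beta_1$-field has no increasing sequence of length $\omega_2$, so no ultrapower $\mathbb{R}^\omega/U$ by a non-principal $U$ is $\beta_1$ when $\mathfrak{b}>\aleph_1$. Our method therefore says nothing about Woodin's question whether discontinuous homomorphisms are consistent with Martin's Axiom and the failure of CH (see \cite{Aoki2024}).
\end{remark}

The preparatory forcing was used only to obtain a support lattice. We do not know whether it can be omitted, that is, whether adding any number of Cohen reals to an arbitrary model of CH always yields a $\beta_1$ ultrapower.

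\end{document}
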